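\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cT}{{\cal T}}
\newcommand{\cX}{{\cal X}}
\newcommand{\sv}{{\sf v}}
\newcommand{\sw}{{\sf w}}
\newcommand{\st}{{\sf t}}
\newcommand{\sC}{{\sf C}}
\newcommand{\sV}{{\sf V}}
\newcommand{\ep}{\epsilon}
\newcommand{\Ad}{\mathop{\rm Ad}\nolimits}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\debproof}{\noindent\textbf{Proof:} }
\newcommand{\finproof}{{\hfill\rule{5pt}{5pt}}\medskip}
\newtheorem{coro}{Corollary}
\newtheorem{lemm}{Lemma}
\newtheorem{thm}{Theorem}

\begin{document}

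\begin{center}
{\Large\textbf{Spinon Structure of the Massless XXZ Chain}}

\vspace{5mm}
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The infinite XXZ chain with anisotropy $\cos\gamma$, $0<\gamma<\pi/2$, is diagonalised in a ground state obtained from the scaling limit of elliptic vertex operators. The sector of zero magnetisation is the whole neutral Fock space of the sine-Gordon $S$-matrix, and the neutral half-chain algebra is the neutral sine-Gordon wedge algebra. The $R$-matrix of the chain and the $S$-matrix are the two structure matrices, with parameters $r=\pi/\gamma$ and $r-1$, of the deformed double Yangian ${\cal D}Y_r(sl(2))_1$. In the sector of magnetisation $m$ the number of spinons is finite if $m\gamma\in\pi\ZZ$, and infinite otherwise. In particular, states with finitely many spinons contribute nothing to transverse spin correlations.
\end{abstract}

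\section{Introduction}

The excitations of the Heisenberg antiferromagnet were identified as spinons by Faddeev and Takhtajan \cite{FT}. For the massive XXZ chain, a description of the whole space of states was proposed in \cite{DFJMN}. It uses vertex operators of type I, which add a site to a half-infinite chain, and of type II, which create spinons. The elliptic algebra $\cA_{q,p}(\widehat{sl}(2)_c)$ was introduced in \cite{FIJKMY} to do the same for the XYZ chain, and its vertex operators were obtained as formal series in the nome in \cite{JKOS}.

\medskip

The scaling limit of this algebra was studied in \cite{JKM,KLP}. Arnaudon, Avan, Frappat and Rossi extended it to $sl(N)$ under the name of deformed double Yangian ${\cal D}Y_r(sl(N))_c$ \cite{AFRR}. Its exchange relation involves two trigonometric matrices, with parameters $r$ and $r-c$. For $N=2$ and $c=1$ it was proposed by Jimbo, Konno and Miwa \cite{JKM}, following Lukyanov \cite{Luk}, as the structure which solves the massless chain
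\begin{equation}
H=-\frac12\sum_{j\in\ZZ}\big(\sigma^x_j\sigma^x_{j+1}+\sigma^y_j\sigma^y_{j+1}-\cos\gamma\;\sigma^z_j\sigma^z_{j+1}\big),\qquad \gamma=\pi/r .
\label{ham}
\end{equation}
The first matrix is then the six-vertex $R$-matrix and the second is the sine-Gordon $S$-matrix. The states are expected to be multi-spinon states. The computation of structure factors in \cite{CKSW} rests on this picture.

\medskip

To our knowledge the picture has not been established for any $0<\gamma<\pi/2$. As stressed in \cite{AFRR}, the scaled exchange relations do not even fix a mode expansion. The rigorous results in infinite volume concern the ground state and its correlations \cite{KMT,Koz,Ryan}, and do not describe the space of excitations. There is also evidence that the picture is incomplete. Finite-size data indicate that the two-spinon part of the transverse structure factor vanishes \cite{BKM}, and for the XX chain the same was conjectured for every fixed number of spinons \cite{AKMW}.

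We determine here, for all $0<\gamma<\pi/2$, where the spinon picture holds and where it fails. As in \cite{JKM,CKSW}, the ground state is obtained as a limit of XYZ ground states. The ground state of (\ref{ham}) is expected to be unique, but we neither prove nor use this.

\medskip

In a first part (Sections 2 and 3) we reverse the usual order and derive the chain from the $S$-matrix. We start from the wedge algebra of Lechner \cite{Lec,LS,CL} for the elliptic $S$-matrix, and apply the endomorphism defined by one Blaschke factor, in the manner of Longo and Witten \cite{LW}. This splits off exactly one spin $\frac12$. The exchange matrix of two such spins is the $S$-matrix with its parameter raised by one, up to a sign (Theorem \ref{thmR}). This gives the level one vertex operators on a Hilbert space, at finite nome.

In a second part (Sections 4 and 5) we take the scaling limit, using a uniform bound on the number of soft spinons. The sector of zero magnetisation is the entire neutral sine-Gordon Fock space (Theorem \ref{thmF}). Every sector has a spectral decomposition in terms of spinon rapidities, but for magnetisation $m$ their number is infinite unless $m\gamma\in\pi\ZZ$ (Theorem \ref{thmC}). The conclusion lists what remains open.

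\section{The elliptic $S$-matrix and its wedge algebra}

\subsection{Definition of the elliptic $S$-matrix}

Let $\xi=r-1>1$ and $0<\kappa\le1$. We set
\[
x=e^{-\pi\kappa},\qquad s=x^\xi,\qquad z=e^{i\kappa\theta},\qquad \ell=\pi/\kappa,\qquad (u;p)=\prod_{n\ge0}(1-up^n),
\]
and define
\begin{gather}
\nu(u)=\frac{(x^4u^2;x^4)}{(x^2u^2;x^4)},\qquad \mu(u)=\prod_{k\ge0}\frac{\nu(s^ku)}{\nu(s^{k+1}u/x)},\\
\phi_0(u)=\frac{(s^2u/x;s^2)}{(xu;s^2)\,\mu(u)},\qquad
\phi_1(u)=\frac{(-su/x;s^2)}{(-sxu;s^2)\,\mu(u)},\qquad
\lambda_\ep(z)=-z^\ep\,\frac{\phi_\ep(1/z)}{\phi_\ep(z)} .
\end{gather}
The functions $\phi_0,\phi_1$ are holomorphic near $|u|\le1/x$ and have no zero in $|u|\le1$. One has $\nu(u)\nu(xu)=(1-x^2u^2)^{-1}$ and, for either sign of $s$,
\begin{equation}
\begin{aligned}
\nu(su/x)\,\phi_1(-su)&=(1-xu)\,\nu(u)\,\phi_0(u),\\
(1+su/x)\,\nu(su/x)\,\phi_0(-su)&=\nu(u)\,\phi_1(u).
\end{aligned}
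\label{feq}
\end{equation}

Complex conjugation and matrix elements on $\CC^2$ refer to the standard basis $e_1,e_2$. The Pauli matrices refer to the basis $e_\pm=(e_1\pm ie_2)/\sqrt2$. Put
\[
\sv_\pm=e_+\otimes e_-\pm e_-\otimes e_+,\qquad \sw_\pm=e_+\otimes e_+\pm e_-\otimes e_- .
\]
The matrix $S_\kappa(\theta)$, written in braid form, is defined by its eigenvalues
\begin{equation}
\lambda_0(z),\quad -\lambda_1(-z),\quad \lambda_0(-z),\quad \lambda_1(z)\qquad\mbox{on}\qquad \sv_+,\quad\sv_-,\quad\sw_+,\quad\sw_- .
\label{defS}
\end{equation}
Let $P$ be the permutation matrix. After exchanging $e_1$ and $e_2$ in the second factor, $-S_\kappa(\theta)$ is $PR^*(1/z)$, where $R^*$ is the normalised eight-vertex matrix of \cite{FIJKMY,JKM} at $q=-x$, $p^{*1/2}=s$. We use its known properties \cite{Bax,FIJKMY}, with $S_j$ acting on the factors $j,j+1$:

\noindent -- Yang--Baxter equation:
\begin{equation}
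S_1(\theta)S_2(\theta+\theta')S_1(\theta')=S_2(\theta')S_1(\theta+\theta')S_2(\theta);
\label{ybe}
\end{equation}
-- Unitarity, for real $\theta$:
\begin{equation}
S(\theta)^*=S(-\theta)=S(\theta)^{-1},\qquad S(0)=-1;
\end{equation}
-- Crossing: $S$ is holomorphic and bounded in $0\le{\rm Im}\,\theta\le\pi$, and
\begin{equation}
\bra{ac}S(i\pi+\theta)\ket{db}=\bra{cb}S(-\theta)\ket{ad};
\label{cross}
\end{equation}
-- Quasi-periodicity: $S(\theta+\ell)=\sigma^x_1S(\theta)\sigma^x_2$.

\subsection{Scaling limit of the $S$-matrix}

The scaling limit is $\kappa\to0$ at fixed $\theta$. Estimates are uniform in $\kappa$, and in $\xi$ on compact subsets of $(1,\infty)$, unless stated otherwise. Set $\eta_\xi=-e^{i\pi/\xi}$ and
\begin{gather*}
t_+(\theta)=\frac{\sinh\frac{i\pi+\theta}{2\xi}}{\sinh\frac{i\pi-\theta}{2\xi}},\qquad
t_-(\theta)=\frac{\cosh\frac{i\pi+\theta}{2\xi}}{\cosh\frac{i\pi-\theta}{2\xi}},\qquad
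K(t)=1-\tanh\frac{\pi t}2\coth\frac{\pi\xi t}2,\\
\rho_\kappa(\theta)=-e^{i\kappa\theta(1-1/\xi)}\frac{\mu(z)}{\mu(1/z)},\qquad
\rho_0(\theta)=-\exp\Big(i\int_0^\infty K(t)\sin\theta t\,\frac{dt}t\Big).
\end{gather*}
Let $S_0(\theta)$ have the eigenvalues $\rho_0t_\pm$ on $\sv_\pm$ and $\rho_0$ on $\sw_\pm$. This is the sine-Gordon $S$-matrix, which also satisfies (\ref{ybe})--(\ref{cross}) \cite{ZZ}.

\begin{lemm}\label{lemS}
On the real line $S_\kappa'$ is uniformly bounded, and $S_\kappa\to S_0$, $S_\kappa'\to S_0'$ locally uniformly. For $0\le\pm\theta\le\ell/2$,
\begin{equation}
S_\kappa(\theta)/\rho_\kappa(\theta)=P\,\eta_\xi^{\pm(1-\sigma^z\otimes\sigma^z)/2}+O(e^{-|\theta|/\xi}),
\label{asym}
\end{equation}
and the derivative of the left-hand side is $O(e^{-|\theta|/\xi})$.
\end{lemm}

\debproof The eigenvalues of $S_\kappa/\rho_\kappa$ are the symmetric products
\[
\prod_{n\ {\rm even}}t_\pm(\theta+n\ell)\quad\mbox{on }\sv_\pm,\qquad
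\prod_{n\ {\rm odd}}t_\pm(\theta+n\ell)\quad\mbox{on }\sw_\pm .
\]
Indeed both sides have the same zeros and poles, the same multipliers under the shifts by $2\ell$ and $2\pi i\xi$, and the value $1$ at $\theta=0$. As $\theta\to+\infty$ one has $t_\pm(\theta)=t_\pm(-\theta)^{-1}=\pm\eta_\xi+O(e^{-\theta/\xi})$, with derivative $O(e^{-\theta/\xi})$. Finally $\log(\mu(z)/\mu(1/z))=i\sum_{j\ge1}K(2\kappa j)\sin(2\kappa j\theta)/j$ is a Riemann sum for the integral in $\rho_0$, and $K$ decays exponentially. All assertions follow.
\finproof

The $R$-matrix of the chain will be
\begin{equation}
R_\kappa(\beta)=\big(S_\kappa(\beta)/\rho_\kappa(\beta)\big)\Big|_{\xi\to\xi+1=r} .
\end{equation}
Up to scalar factors and the constant gauge transformation of \cite{JKM}, $R_0$ and $S_0$ are the $N=2$ matrices of \cite{AFRR} with parameters $r$ and $r-1$. One has $R_\kappa(0)=1$, and ${\sf h}_\kappa=-iR_\kappa'(0)$ is an XYZ interaction. Its limit is
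\begin{equation}
{\sf h}_0=-\frac{1}{2v}\big(\sigma^x\otimes\sigma^x+\sigma^y\otimes\sigma^y-\cos\gamma\,(\sigma^z\otimes\sigma^z-1)\big),\qquad v=\frac{\pi\sin\gamma}\gamma .
\label{hzero}
\end{equation}

\subsection{Definition of the wedge algebra}

Here $0\le\kappa\le1$. Let $I=(-\ell/2,\ell/2)$, with $I=\RR$ if $\kappa=0$. Consider functions $\Psi:\RR^n\to(\CC^2)^{\otimes n}$, subject for $\kappa>0$ to $\Psi(\ldots,\theta_j+\ell,\ldots)=\sigma^x_j\Psi$. The operators
\[
(T_j\Psi)(\theta_1,\ldots,\theta_n)=S_j(\theta_{j+1}-\theta_j)\,\Psi(\ldots,\theta_{j+1},\theta_j,\ldots)
\]
represent the symmetric group. The invariant functions, with $\|\Psi\|^2=\frac1{n!}\int_{I^n}|\Psi|^2$, form the $n$-particle subspace of the Fock space $\cF_\kappa$. Its vacuum is $\Omega$. The left and right creation operators are
\begin{align*}
a^*(h)\Psi&=(1+T_1+T_2T_1+\dots+T_n\cdots T_1)(h\otimes\Psi),\\
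a'^*(h)\Psi&=(1+T_n+T_{n-1}T_n+\dots+T_1\cdots T_n)(\Psi\otimes h).
\end{align*}
Their adjoints $a(h)$ and $a'(h)$ contract the first and the last variable with $h$. We write $\Gamma(u)=\bigoplus_nu^{\otimes n}$ and $\sC=\Gamma(\sigma^x)$. The boost $B(\beta)$ replaces every $\theta_j$ by $\theta_j-\beta$.

\begin{lemm}\label{lemB}
The norms of $a(h)$ and $a'(h)$ are at most $C\sum_{j\in\ZZ}\|h\|_{L^2(I\cap[j,j+1])}$.
\end{lemm}

\debproof Let $G$ be $S+1$ times a smooth cutoff at scale $\delta$, equal to $1$ on $[-\delta,\delta]$. Write $G(\theta)=\int e^{it\theta}\widehat G(t)\,dt$. Then $\|\widehat G\|_1\le C\|G\|_2^{1/2}\|G'\|_2^{1/2}=O(\delta)$. Fix $\delta$ so that the $L^1$ norms of the entries of $\widehat G$ sum to at most $\frac12$.

Let $\varphi$ be a scalar unit vector supported in a subinterval of $I$ of length $\delta$, and put $\varphi_t=e^{it\theta}\varphi$. The definitions give
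\[
a(\varphi e_i)a^*(\varphi e_i)=1-\sum_ka^*(\varphi e_k)a(\varphi e_k)+\sum_{k,l}\int\bra{ik}\widehat G(t)\ket{il}\,a^*(\varphi_te_k)a(\varphi_te_l)\,dt .
\]
Let $M_n$ be the supremum of the norms of all such $a^*(\varphi e_i)$ on $n$-particle vectors. Then $M_0=1$ and $M_n^2\le1+\frac12M_{n-1}^2$, so $M_n^2\le2$. Cutting $h$ into pieces gives the bound. The proof for $a'$ is the same.
\finproof

Let $\cD$ consist of the $\CC^2$-valued functions $f$, holomorphic near $|{\rm Im}\,\theta|\le\pi/2$, which satisfy $f(\theta+\ell)=\sigma^xf(\theta)$ if $\kappa>0$ and $f=O(e^{-|\theta|})$ if $\kappa=0$. A decaying function is used at $\kappa>0$ through its periodisation $\sum_n(\sigma^x)^nf(\theta+n\ell)$. With $f_\pm(\theta)=f(\theta\pm i\pi/2)$, we set
\begin{equation}
\psi(f)=a^*(f_-)+a(\overline{f_+}),\qquad \psi'(f)=a'^*(f_+)+a'(\overline{f_-}).
\end{equation}
The wedge algebra $\cM_\kappa$ is the von Neumann algebra generated by the $\psi(f)$. The next lemma belongs to the theory of \cite{Lec,LS,CL}; we include the proof to fix conventions.

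We shall use Takesaki's theorem \cite{Tak} in the following form. Let $\Omega$ be cyclic and separating for $\cM$, with modular data $\Delta,J$. Let $\cA\subset\cM$ be a von Neumann subalgebra invariant under $\Ad\Delta^{it}$, and let $p$ project onto $\overline{\cA\Omega}$. Then $p$ commutes with $\Delta$ and $J$, and there is a conditional expectation $E:\cM\to\cA$ with $pXp=E(X)p$.

\begin{lemm}\label{lemM}
The vector $\Omega$ is cyclic and separating for $\cM_\kappa$, and $\Delta^{it}=B(2\pi t)$. The commutant $\cM_\kappa'$ is generated by the $\psi'(g)$.
\end{lemm}

\debproof Left and right creation operators commute. On $n$-particle vectors, $[a(h),a'^*(k)]$ is multiplication by $\sum_{a,b}\int_I\overline{h_a}\,\cT_{ab}\,k_b\,d\theta$, where
\[
\cT_{ab}(\theta)=\bra a_1\,S_1(\theta_1-\theta)\cdots S_n(\theta_n-\theta)\,\ket b_{n+1}.
\]
By (\ref{cross}), $\cT_{ab}(\theta-i\pi)=\cT_{ab}(\theta)^*$. A shift of contour then gives $[\psi(f),\psi'(g)]=0$. The vacuum is cyclic for both families, since the $f_\pm$ are dense.

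For entire $f$, moving $\psi(f)$ around the vacuum by means of $\psi'(f(\cdot-i\pi))$ gives
\[
\langle\Omega,X\psi(f)\Omega\rangle=\langle\Omega,\psi(f(\cdot-2\pi i))X\Omega\rangle,\qquad X\in\cM_\kappa .
\]
Convolution with Gaussians shows that such fields generate $\cM_\kappa$. This KMS condition identifies the modular group. The algebra of the $\psi'(g)$ is boost invariant and has $\Omega$ as a cyclic vector, so it is all of $\cM_\kappa'$ by Takesaki's theorem.
\finproof

If $X\in\cM_\kappa$, then $a'(\overline{g_-})X\Omega=Xg_+-a'^*(g_+)X\Omega$. Take $\overline{g_-}=h_k=e^{-\theta^2+ik\theta}e_a$. Lemma \ref{lemB}, and the same argument on the left, give
\begin{equation}
\|a'(h_k)X\Omega\|\le Ce^{\pi k}\|X\|\quad(X\in\cM_\kappa),\qquad
\|a(h_k)X\Omega\|\le Ce^{-\pi k}\|X\|\quad(X\in\cM_\kappa').
\label{freq}
\end{equation}

\section{Vertex operators in the elliptic case}

In this section $\kappa>0$ is fixed, and $\cM=\cM_\kappa$.

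\subsection{Mode expansion and lowest weight modules}

The components $f_1,f_2$ of $f\in\cD$ are respectively even and odd in $z$. We identify $f$ with the scalar function $f_1+f_2$ on the annulus $x^{1/2}\le|z|\le x^{-1/2}$. On scalar functions of total parity $(-1)^\ep$, (\ref{defS}) gives $(T_1F)(z_1,z_2)=\lambda_\ep(z_2/z_1)F(z_2,z_1)$. The modes
\[
\psi_n=(\ell\,\phi_0(x))^{-1/2}\,\psi(z^n)
\]
satisfy $\psi_n^*=\psi_{-n}$ and $\|\psi_n\|\le C_\kappa x^{-|n|/2}$. They generate $\cM$.

\begin{lemm}\label{lemrel}
Write $\phi_\ep(u)=\sum_k\phi_{\ep,k}u^k$, and put $Y_{m,n}=\sum_{k\ge0}\phi_{\ep,k}\,\psi_{m+k}\psi_{n-k}$ with $\ep\equiv m+n$ mod $2$. Then
\begin{equation}
Y_{m,n}+Y_{n-\ep,\,m+\ep}=(x^m+x^{-m})\,\delta_{m+n,0}.
\label{rel}
\end{equation}
\end{lemm}

\debproof The series converge in norm, because the radius of convergence of $\phi_\ep$ exceeds $1/x$. Since $\Omega$ is separating, it is enough to apply both sides to $\Omega$. The two-particle part is proportional to $(1+T_1)F$ with $F=\phi_\ep(z_1/z_2)(z_1^mz_2^n+z_1^{n-\ep}z_2^{m+\ep})$, and $T_1F=-F$. The vacuum part follows from $\langle\Omega,\psi_m\psi_{-m}\Omega\rangle=x^m/\phi_0(x)$.
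\finproof

A vector in a representation of $\cM$ is called \emph{lowest} if it is killed by all $\psi_{-n}$ with $n>0$.

\begin{lemm}\label{lemH}
There is an irreducible representation $\cH$ of $\cM$ with a lowest unit vector $\ket0$, unique up to a phase, such that $\psi_0\ket0=\ket0$. The vectors
\begin{equation}
\psi_{n_1}\cdots\psi_{n_j}\ket0,\qquad n_1>\dots>n_j\ge1,
\label{pbw}
\end{equation}
are total, and the degree $\sum n_i$ defines a self-adjoint operator $D$. The map $\psi_n\mapsto(\psi_n,-\psi_n)$ extends to an isomorphism $\cM\simeq{\cal B}(\cH)\oplus{\cal B}(\cH)$.
\end{lemm}

\debproof Let $\langle\cdot\rangle$ be the vacuum state, and let $u_n$ be the partial isometry in the polar decomposition of $\psi_{-n}$. Then $\Delta u_n\Omega=x^{-2n}u_n\Omega$, whence $\langle u_n^*u_n\rangle=x^{2n}\langle u_nu_n^*\rangle\le x^{2n}$. These projections lie in the centraliser, on which the state is a trace. Therefore
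\[
\Big\langle\bigvee_{n>k}u_n^*u_n\Big\rangle\le\sum_{n>k}x^{2n}\longrightarrow0 .
\]
As the state is faithful, every non-zero normal representation contains, for some $k$, a vector $y\ne0$ killed by all $\psi_{-n}$ with $n>k$.

We claim that any monomial applied to $y$ is a finite combination, with universal coefficients, of vectors $\psi_{n_1}\cdots\psi_{n_j}y$ of the same degree with $n_1>\dots>n_j\ge-k$. In particular it vanishes when its degree is below $-k(k+1)/2$.

Use induction on the length. We may then discard the monomials having a proper right segment of degree below $-k(k+1)/2$. For $m\le n$, (\ref{rel}) expresses $\psi_m\psi_n$ through a constant and the products $\psi_{m+i}\psi_{n-i}$ with $i\ge1$. Such a replacement lowers the sum of the degrees of the proper right segments. This sum is bounded below, which proves the claim.

A non-zero monomial vector of minimal degree is therefore lowest. By the claim with $k=0$, $\psi_0$ preserves the lowest vectors, and $\psi_0^2=1$ on them by (\ref{rel}). The claim also determines the expectation of every monomial in a lowest unit vector with $\psi_0=\pm1$, and shows that different degrees are orthogonal. So each sign gives at most one cyclic representation.

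In such a representation a lowest vector is orthogonal to all positive degrees, hence unique up to a scalar. Since every invariant subspace contains one, the representation is irreducible. The automorphism $\Ad\Gamma(-1)$ exchanges the two signs, so both occur.
\finproof

\subsection{Vertex operators of type I}

Put $\iota=ix^{1/2}$. We use the Blaschke factor
\begin{equation}
b=\iota\,(z^{-1}-z)\,\nu(z)\nu(1/z)=\tanh\frac\theta2\,\prod_{n\ge1}\tanh\frac{n\ell+\theta}2\tanh\frac{n\ell-\theta}2 .
\end{equation}
The two expressions agree because they are elliptic with the same zeros and poles, positive on $(0,\ell)$, and satisfy $b(\theta+i\pi)=1/b(\theta)$. For real $\theta$,
\begin{equation}
|b_-|=1,\qquad \overline{b_+}=b_-,\qquad b_-'/b_-=i\varepsilon_\kappa,\qquad \varepsilon_\kappa(\theta)=\sum_{n\in\ZZ}\frac1{\cosh(\theta+n\ell)} .
\end{equation}
Multiplication by $b_-$ of scalar functions can be second quantised. Hence $\psi(f)\mapsto\psi(bf)$ defines a normal endomorphism of $\cM$.

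\begin{lemm}\label{lemV}
There is an isometry $V$ of $\cH$ with $\psi(bf)V=V\psi(f)$. For $|\zeta|=1$ let $V(\zeta)=\zeta^DV\zeta^{-D}$. The ranges of $V(\zeta)$ and $V(-\zeta)$ are orthogonal complements, and $\psi(b(\zeta z)f)V(\zeta)=V(\zeta)\psi(f)$.
\end{lemm}

\debproof Let $y\in\cH$ be lowest for the representation $\psi(f)\mapsto\psi(bf)$. Apply this property to
\begin{equation}
f=z^n/\nu(1/z),\qquad bf=\iota\,z^{n-1}/\nu(z/x),
\label{testf}
\end{equation}
with $n<0$. For $j\ge2$, it expresses $\psi_{-j}y$ through the $\psi_{-j+i}y$ with $i\ge1$. By (\ref{pbw}) and induction on the degree, $y$ is determined by its scalar products with $\ket0$ and $\ket1=\psi_1\ket0$. The representation thus has at most two irreducible summands.

Since $b$ is odd in $z$, the operator $(-1)^D$ preserves the space of such $y$ and anticommutes with $\psi(b)$. There is therefore exactly one summand of each sign, and $(-1)^D$ exchanges them. Take for $V$ the intertwiner onto the positive one, and conjugate by $\zeta^D$.
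\finproof

Let $Z(z)=\sum_n\psi_nz^n$, where $z$ is now a formal variable. The intertwining relation for the functions (\ref{testf}), $n\in\ZZ$, reads
\begin{equation}
L(z):=\frac{V\,Z(z)}{\nu(z)}=\frac{\iota z\,Z(z)\,V}{\nu(1/xz)} .
\label{defL}
\end{equation}
It follows that
\begin{equation}
L(z)\ket0=V\ket0+O(z),\qquad \bra0L(z)=\iota z\bra0V+\iota\bra1V+O(z^{-1}).
\label{ends}
\end{equation}
For $y$ of finite degree, $\bra0L(z)y$ is thus a Laurent polynomial of degree at most $1$. In particular
\begin{equation}
\bra0L(z)\ket0=c\,(1+\iota z),\qquad c=\bra0V\ket0=\iota\bra1V\ket0 .
\label{vac}
\end{equation}
Here $c\ne0$, since these two matrix elements determine $V\ket0$.

The next lemma is a form of the quasi-periodicity of the $L$-operator postulated in \cite{FIJKMY}; see \cite[eq. (2.22)]{JKM}. It produces the shift $\xi\to\xi+1$.

\begin{lemm}\label{lemQ}
For $y$ of finite degree, $\bra0L(\pm1)(sx)^Dy=\pm\iota\,\bra0L(\mp1/x)\,y$.
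\end{lemm}

\debproof Let $V^{(\delta)}$ be the part of $V$ which changes the degree by $\delta$ mod $2$, and put $\Lambda_\delta(z;y)=\bra0V^{(\delta)}Z(z)y/\nu(z)$. For $y$ of degree $d$ and $\ep\equiv\delta+d$, consider
\[
F(z,w)=z^\ep\,\phi_\ep(w/z)\,\nu(w)^{-1}\,\Lambda_\delta(z;Z(w)y).
\]
This is a Laurent series in $w$, of even total degree. Its coefficients are Laurent polynomials in $z$ of degree at most $1+\ep$. Dividing the generating form of (\ref{rel}) by $\nu(z)\nu(w)$ gives
\begin{equation}
F(z,w)+F(w,z)=(1-\ep)\,\bra0V^{(\delta)}y\;\sum_{n\in\ZZ}\Big[(1-x^2z^2)\Big(\frac w{xz}\Big)^n+(1-z^2)\Big(\frac{xw}z\Big)^n\Big].
\label{FF}
\end{equation}
The term $F(w,z)$ contains no $w^n$ with $n\ge2+\ep$. Hence
\[
(1-x^2w)^{1-\ep}F(1/x,w)\qquad\mbox{and}\qquad(1-w/x)^{1-\ep}F(1,w)
\]
are Laurent polynomials of degree at most $2$.

By (\ref{FF}) again, $(w/z+z/w-x-1/x)^{1-\ep}F(z,w)$ is an antisymmetric Laurent polynomial. Being even, it vanishes at $w=\pm z$. The two polynomials above are thus divisible by $1-x^2w^2$ and $1-w^2$ respectively. So neither $\chi_\ep(w)\Lambda_\delta(1/x;Z(w)y)$ nor $\tilde\chi_\ep(w)\Lambda_\delta(1;Z(w)y)$ contains positive powers of $w$, where
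\[
\chi_\ep(w)=(1-x^2w)^{1-\ep}\phi_\ep(xw)\,\nu(xw),\qquad
\tilde\chi_\ep(w)=(1-w/x)^{1-\ep}\phi_\ep(w)\,\nu(w/x).
\]

Equations (\ref{feq}) say that $\tilde\chi_{1-\ep}(-sxw)=\chi_\ep(w)$. The functionals $\Lambda_\delta(1/x;\cdot)$ and $\Lambda_{1-\delta}(1;(-sx)^D\,\cdot)$ therefore obey the same recursion, which gives their value on $\psi_ny$, $n\ge1$, in terms of lower degrees. They are proportional, and (\ref{vac}) fixes the constants:
\[
\Lambda_1(1;(-sx)^Dy)=\iota\,\Lambda_0(1/x;y),\qquad \Lambda_0(1;(-sx)^Dy)=-\iota\,\Lambda_1(1/x;y).
\]
Add and subtract these, using $(\Lambda_0-\Lambda_1)(z;y)=\bra0L(-z)(-1)^Dy$.
\finproof

For real $\beta$ let $V_\pm(\beta)=V(\pm e^{-i\kappa\beta})(-1)^D$. By Lemma \ref{lemV}, the formula
\[
\sV(\beta_1,\ldots,\beta_n)(e_{\ep_1}\otimes\dots\otimes e_{\ep_n}\otimes y)=V_{\ep_1}(\beta_1)\cdots V_{\ep_n}(\beta_n)\,y,\qquad \ep_j=\pm,
\]
defines a unitary from $(\CC^2)^{\otimes n}\otimes\cH$ onto $\cH$.

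\begin{thm}\label{thmR}
The vertex operators obey the exchange relation
\[
\sV(\beta_1,\beta_2)=-\sV(\beta_2,\beta_1)\;S_\kappa(\beta_2-\beta_1)\Big|_{\xi\to\xi+1}.
\]
\end{thm}

\debproof Put $G_0(u)=\bra0Vu^DV\ket0$ and $G_1(u)=\bra1Vu^DV\ket0$. These series converge absolutely for $|u|\le1$. By (\ref{defL}), one has in $\CC[[z,u/z]]$
\[
\frac{\bra0L(z)u^DV\ket0}{\nu(u/xz)}=\frac u{\iota z}\,\frac{\bra0Vu^DL(z/u)\ket0}{\nu(z)} .
\]
By (\ref{ends}), the left side gives the coefficients of $z^j$ for $j\ge0$, and the right side gives those for $j\le-1$. Hence
\[
\bra0L(z)u^DV\ket0=\iota\,\nu(u/xz)\,\big[(z-u/xz)\,G_0(u)+G_1(u)\big].
\]
Apply Lemma \ref{lemQ}, degree by degree, to $u^DV\ket0$. The two signs give
\begin{align*}
\nu(su)\,\iota G_1(sxu)&=(1-xu)\,\nu(u)\,G_0(u),\\
(1-su)\,\nu(su)\,G_0(sxu)&=\nu(u)\,\iota G_1(u).
\end{align*}
This is (\ref{feq}) with $s$ replaced by $-sx$. It determines a power series solution from its constant terms, which are $G_0(0)=\iota G_1(0)=c^2$. Therefore $\iota^\ep G_\ep=c^2\phi_\ep|_{s\to-sx}$.

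By Lemma \ref{lemV}, the intertwiners from $\psi(f)$ to $\psi(b(\zeta_1z)b(\zeta_2z)f)$ have the basis
\[
W_\ep(\zeta_1,\zeta_2)=V(\zeta_1)V(\zeta_2)+(-1)^\ep V(-\zeta_1)V(-\zeta_2),\qquad \ep=0,1 .
\]
Its two elements have opposite parities under $\Ad(-1)^D$, so $W_\ep(\zeta_1,\zeta_2)$ is a multiple of $W_\ep(\zeta_2,\zeta_1)$. Since $\bra\ep W_\ep(\zeta_1,\zeta_2)\ket0=2\zeta_1^\ep G_\ep(\zeta_2/\zeta_1)$, the factor is $-\lambda_\ep(\zeta_1/\zeta_2)|_{s\to-sx}$.

With $\zeta_j=e^{-i\kappa\beta_j}$, the map $\sV(\beta_1,\beta_2)$ takes $\sv_+,\sv_-,\sw_+,\sw_-$ to
\[
W_0(\zeta_1,\zeta_2),\quad W_1(\zeta_1,\zeta_2),\quad W_0(\zeta_1,-\zeta_2),\quad W_1(\zeta_1,-\zeta_2).
\]
Now $W_\ep(-\zeta_2,\zeta_1)=(-1)^\ep W_\ep(\zeta_2,-\zeta_1)$. Changing the sign of $s$ fixes $\lambda_0(z)$ and turns $\lambda_1(z)$ into $-\lambda_1(-z)$. Since $sx=x^{\xi+1}$, comparison with (\ref{defS}) gives the result.
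\finproof

\subsection{Definition of the spin chain}

We identify ${\cal B}(\cH)$ with the even part of $\cM$, which is the diagonal in Lemma \ref{lemH}. For a matrix $A$ on $n$ spins and $\vec\beta\in\RR^n$, the operator $\pi_{\vec\beta}(A)=\sV(\vec\beta)(A\otimes1)\sV(\vec\beta)^*$ then acts on $\cF_\kappa$. Let
\[
U_\beta=\Gamma\big(-i\sigma^z\,b_-(\cdot-\beta)\big),\qquad U=U_0,\qquad H_\kappa(\beta)=\sum_j\varepsilon_\kappa(\theta_j-\beta),
\]
so that $\partial_\beta U_\beta=-iH_\kappa(\beta)U_\beta$. On scalar test functions, $\Ad U_\beta$ acts by $f(z)\mapsto b(e^{-i\kappa\beta}z)f(-z)$. Thus $U_\beta\psi(f)U_\beta^*$ acts on $\cH$ as $\sV(\beta)(\sigma^z\otimes\psi(f))\sV(\beta)^*$. Together with Theorem \ref{thmR}, this gives
\begin{gather}
\pi_{\vec\beta,\beta}(A\otimes1)=\pi_{\vec\beta}(A),\qquad
\pi_{\beta,\vec\beta}(1\otimes A)=U_\beta\,\pi_{\vec\beta}(A)\,U_\beta^*,
\label{pi1}\\
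\pi_{\ldots,\beta_j,\beta_{j+1},\ldots}(A)=\pi_{\ldots,\beta_{j+1},\beta_j,\ldots}\big(\Ad R_j(\beta_{j+1}-\beta_j)\,A\big),
\label{pi2}
\end{gather}
where $R=R_\kappa$. Moreover $\Ad B(\beta)$ adds $\beta$ to every $\beta_j$, and $\Ad\sC$ flips all spins.

By (\ref{pi1}), the maps $\pi_{0,\ldots,0}$ on the sites $1,\ldots,n$ extend to a representation $\pi^\kappa$ of the quasi-local algebra of the chain on $\ZZ$, in which $U$ implements the shift $\tau$. Let $\omega_\kappa$ be its vacuum state. We say that $A$ has \emph{charge} $m$ if $[\frac12\sum_j\sigma^z_j,A]=mA$, and that it is \emph{neutral} if $m=0$. A neutral $A$ on the sites $1,\ldots,n$ commutes with $\sigma^z_1\cdots\sigma^z_n$, so that
\begin{equation}
\pi^\kappa(A)\in\cM\cap U^n\cM'U^{-n}.
\label{local}
\end{equation}

Choose $\beta_0>0$ such that $\|R_\kappa(\beta)-1\|\le\frac14$ for $|\beta|<\beta_0$ and all $0\le\kappa\le1$. For such $\beta$, conjugation by the transfer matrix, with the shift removed, is defined by
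\begin{equation}
\st^\kappa_\beta=\lim_{j\to\infty}\Ad\big(R_j(-\beta)R_{j-1}(-\beta)\cdots R_{-j}(-\beta)\big).
\end{equation}
For local $A$ and large $j$, the successive differences satisfy $d_j=(\Ad R_j(-\beta)-1)d_{j-1}$. The convergence is therefore geometric and uniform in $\kappa\ge0$. The same holds for the inverses, so $\st^\kappa_\beta$ is an automorphism. For local $A$,
\begin{equation}
\st^\kappa_\beta(A)=A-i\beta\sum_j[({\sf h}_\kappa)_{j,j+1},A]+O(\beta^2).
\label{gen}
\end{equation}

Let $\st^+_\beta$ be the same limit with only the factors $R_j\cdots R_1$. Moving the parameter $\beta$ to infinity by (\ref{pi2}) gives $\pi_{\beta,0,\ldots,0}(A)=\pi^\kappa(\st^+_\beta A)$. Consequently
\begin{equation}
\Ad(U_\beta U^*)\,\pi^\kappa(A)=\pi^\kappa(\st^\kappa_\beta A),\qquad
\Ad B(\beta)\,\pi^\kappa(\sigma^a_j)=\pi^\kappa\big((\st^\kappa_\beta\tau)^{j-1}\st^+_\beta\sigma^a_1\big)\quad(j\ge1).
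\label{cov}
\end{equation}
Since $H_\kappa(0)\ge0$, (\ref{gen}) and (\ref{cov}) show that $\omega_\kappa$ is a ground state of the XYZ chain with interaction ${\sf h}_\kappa$.

\section{Scaling limit of the neutral sector}

By restriction to $\theta_1<\dots<\theta_n$ in $I$, every $\cF_\kappa$ becomes a subspace of $\cF=\cF_0$. Operators are extended by zero. By Lemmas \ref{lemS} and \ref{lemB}, the operators $\psi(f)$, $\psi'(f)$, $U_\beta$, $B(\beta)$ and their adjoints converge strongly as $\kappa\to0$. In the limit, $b=\tanh(\theta/2)$. On $\cF$ there is a soliton charge $Q=\sum_j\sigma^z_j$, where the sum runs over particles. We write $\cF^{Q=0}$ for its kernel.

\subsection{Uniform bounds}

\begin{lemm}\label{lemT}
Let $A$ be local of charge $m$, and let $|\beta|\le\ell/2$. Then $\|H_\kappa(\beta)\pi^\kappa(A)\Omega\|\le C_A$. If $m\gamma\in\pi\ZZ$, the bound improves to $C_Ae^{-|\beta|/r}$. The same bounds hold for the mean number of rapidities in $[\beta-1,\beta+1]$ in the vector $\pi^\kappa(A)\Omega$.
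\end{lemm}

\debproof We may take $A$ on the sites $1,\ldots,n$. By (\ref{pi1}) and (\ref{pi2}),
\begin{equation}
U_\beta\,\pi^\kappa(A)\Omega=\pi_{\vec0,\beta}(A_\beta)\Omega,\qquad A_\beta=\Ad\big(R_n(-\beta)\cdots R_1(-\beta)\big)(1\otimes A).
\label{Ab}
\end{equation}
Put $\eta=\eta_r=-e^{i\gamma}$. For $0\le\pm\beta\le\ell/2$, (\ref{asym}) gives
\begin{equation}
A_\beta=A\otimes\eta^{\pm m\sigma^z}+O(e^{-|\beta|/r}),\qquad \partial_\beta A_\beta=O(e^{-|\beta|/r}).
\label{Ainf}
\end{equation}
Adding one more site and using (\ref{pi2}) shows that $\|\pi_{\vec0,\beta}(X)-\pi_{\vec0,\beta'}(X)\|\le C|\beta-\beta'|\,\|X\|$. This difference vanishes if $X$ acts trivially on the last site. Difference quotients in (\ref{Ab}) and Fatou's lemma now give
\[
\|H_\kappa(\beta)\pi^\kappa(A)\Omega\|\le\|\partial_\beta A_\beta\|+C\inf_{A'}\|A_\beta-A'\otimes1\| .
\]
The matrix $\eta^{m\sigma^z}$ is scalar when $m\gamma\in\pi\ZZ$, so both bounds follow. The last assertion holds because $\varepsilon_\kappa\ge1/\cosh$.
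\finproof

\begin{lemm}\label{lemK}
Let $A$ be local and neutral. Along any sequence on which $\kappa\to0$ and $\xi$ converges in $(1,\infty)$, the vectors $\pi^\kappa(A)\Omega$ form a relatively compact subset of $\cF$.
\end{lemm}

\debproof Take $A$ on the sites $1,\ldots,n$, and let $\Psi_j$ be the $j$-particle part of $\pi^\kappa(A)\Omega$. By Lemma \ref{lemT}, the mean number of rapidities is bounded, and the mean number outside $[-\Lambda,\Lambda]$ is $O(e^{-\Lambda/r})$. By the Kolmogorov--Riesz criterion, it remains to show that each $\Psi_j$ is locally $L^2$-continuous under translations, uniformly in $\kappa$. Since $S_\kappa'$ is bounded, it is enough to treat the last variable.

Consider the functions of $\theta\in\RR$, with values in $L^2(I^{j-1})\otimes(\CC^2)^{\otimes j}$,
\[
F_1(\theta)=e^{-\theta^2}(U^{-n}\Psi_j)(\theta,\cdot),\qquad F_2(\theta)=e^{-\theta^2}\Psi_j(\cdot,\theta).
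\]
By (\ref{freq}) and (\ref{local}), their Fourier transforms obey $\|\widehat F_1(k)\|\le Ce^{-\pi k}$ and $\|\widehat F_2(k)\|\le Ce^{\pi k}$. Also $F_2=MF_1$, where $M(\theta)$ is a unitary product of $S$-matrices, constant matrices and factors $b_-$. Its derivative is uniformly bounded.

With $k=-i\partial_\theta$, the operator $Y=1_{k>2\Lambda}M1_{k\le\Lambda}$ solves the Sylvester equation $kY-Yk=-i1_{k>2\Lambda}M'1_{k\le\Lambda}$. Hence $\|Y\|\le\|M'\|_\infty/\Lambda$. The part of $\widehat F_2$ in $|k|>2\Lambda$ thus has norm $O(1/\Lambda)$, as required.
\finproof

\subsection{Definition of the ground state}

From now on $\cM=\cM_0$ and $\st_\beta=\st^0_\beta$. Pass to a subsequence along which $\pi^\kappa(A)\Omega$ converges for all local neutral $A$. For $A$ in the right half-chain, $\pi^\kappa(A)$ commutes with the $\psi'(g)$, so it converges strongly. By translation this holds for all local neutral $A$.

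The limit $\pi$ is a representation of the neutral algebra on $\cF$. It satisfies (\ref{local}) by Lemma \ref{lemM}. The operators $U$, $U_\beta U^*$ and $\sC$ implement $\tau$, $\st_\beta$ and the spin flip. Let $\cA\subset\cM$ be the von Neumann algebra generated by the neutral observables on the sites $j\ge1$. The limits of the maps in (\ref{cov}) preserve the charge, so $\cA$ is invariant under small boosts, and hence under all boosts.

\begin{lemm}\label{lemN}
For every $\xi>1$ the sequence can be chosen so that $Q\,\pi(A)\Omega=0$ for all neutral $A$.
\end{lemm}

\debproof Let $\Psi=\pi(A)\Omega$, with $A$ on the sites $1,\ldots,n$. Choose $f_-=g_+=h_\beta=e^{-(\theta-\beta)^2}e_+$. By (\ref{local}),
\[
\psi(b^nf)\Psi-\psi'(g)\Psi=\pi(A)(b_-^n-1)h_\beta\longrightarrow0\qquad(\beta\to+\infty).
\]
The annihilation parts tend strongly to $0$, so $a^*(h_\beta)\Psi-a'^*(h_\beta)\Psi\to0$. Now $S_0(+\infty)=Pw^{\sigma^z\otimes\sigma^z}$ with $w=e^{-i\pi(1+1/\xi)/2}$. The norm of this difference therefore tends to $\|h_0\|\,\|(w^Q-1)\Psi\|$. For irrational $\xi$ this gives $Q\Psi=0$.

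By compactness, the distance from $\pi^\kappa(A)\Omega$ to $\cF^{Q=0}$ thus tends to $0$ with $\kappa$ at every fixed irrational $\xi$. For rational $\xi$, take irrational $\xi_j\to\xi$ and let $\kappa_j\to0$ fast enough.
\finproof

Fix such a sequence. Let $\omega$ be the state which equals $\lim\omega_\kappa$ on neutral observables and vanishes on those of non-zero charge. It is invariant under $\tau$ and $\st_\beta$. It is a ground state of (\ref{ham}), since by (\ref{hzero}) the inequality $\omega(A^*[H,A])\ge0$ passes to the limit for $A$ of any fixed charge.

Let $\cK=\bigoplus_{m\in\ZZ}\cK_m$ be its GNS space, decomposed by charge, with cyclic vector $\Omega$. The Hamiltonian acts by $HA\Omega=[H,A]\Omega$. The vectors $A\Omega$ with $A$ local are analytic for it, and form a core \cite[Theorem 6.2.4]{BR}. The map $A\Omega\mapsto\pi(A)\Omega$ embeds $\cK_0$ in $\cF^{Q=0}$.

\subsection{Completeness of the spinon states}

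\begin{thm}\label{thmF}
For $0<\gamma<\pi/2$, the sector $\cK_0$ is the whole neutral Fock space $\cF^{Q=0}$ of the sine-Gordon $S$-matrix with $\xi=\pi/\gamma-1$. The Hamiltonian and the shift act as multiplication by
\begin{equation}
\frac{\pi\sin\gamma}\gamma\sum_j\frac1{\cosh\theta_j}\qquad\mbox{and}\qquad\prod_j\tanh\Big(\frac{\theta_j}2-\frac{i\pi}4\Big).
\label{disp}
\end{equation}
The neutral half-chain algebra $\cA$ consists of all elements of $\cM$ which commute with $Q$.
\end{thm}

\debproof On $\cK_0$, (\ref{disp}) follows from the form of $U_\beta$ and from (\ref{gen}) and (\ref{hzero}). Let $p$ project onto $\cK_0$. We show that its range is $\cF^{Q=0}$.

\medskip\noindent
$\bullet$ Step 1: $\overline{\cA\Omega}=\cK_0$. On $\cF^{Q=0}$, $U$ equals $\tilde U=\Gamma(b_-)$. Since $\tilde U\cM\tilde U^*\subset\cM$, the operator $\tilde U$ commutes with $J\Delta^{1/2}$ on $\cM\Omega$. On the same domain, $b(\theta+i\pi)=1/b(\theta)$ gives $\Delta^{1/2}\tilde U=\tilde U^{-1}\Delta^{1/2}$. Hence $J\tilde UJ=\tilde U^{-1}$. The space $\overline{\cA\Omega}$ is invariant under $U$, and under $J$ by Takesaki's theorem. It is therefore invariant under $U^{-1}$, and equals $\cK_0$.

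We thus have $pXp=E(X)p$ for $X\in\cM$, and $X\in\cA$ if and only if $X\Omega\in\cK_0$. The projection $p$ commutes with $\sC$, with boosts, and with $U_\beta U^*$ for $|\beta|<\beta_0$. These last multiplication operators separate the sets of rapidities, by analytic continuation in $\beta$. So $p$ commutes with all symmetric functions of the rapidities. On $n$-particle wave functions it acts by a projection-valued function $p_n(\theta_1,\ldots,\theta_n)$ commuting with the $T_j$.

\medskip\noindent
$\bullet$ Step 2: for scalar $f,g$, the operator $X(f,g)=\sum_{a=1,2}\psi(fe_a)\psi(ge_a)$ belongs to $\cA$. The neutral $\sC$-even part of $\CC^2\otimes\CC^2$ is $\CC\sv_+$. Hence $p_2\sv_+=\chi(\theta_1-\theta_2)\sv_+$, where $\chi$ takes the values $0$ and $1$.

The two-particle part of $X(f,g)\Omega$ is $F\sv_+$, with $F$ real analytic and, for suitable $f,g$, non-zero. That of $E(X(f,g))\Omega$ is $\chi F\sv_+$. By (\ref{freq}), for almost every $\theta_1$ the function $e^{-\theta_2^2}\chi F$ is the boundary value of a Hardy class function in a strip. It vanishes either almost everywhere or almost nowhere. So $\chi\equiv0$ or $\chi\equiv1$.

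Put ${\sf n}(h,h')=\sum_aa^*(he_a)a(h'e_a)$. Lemma \ref{lemB} gives the norm limit
\begin{equation}
{\sf n}(f_-,\overline{g_+})=\lim_{k\to+\infty}e^{-\pi k}\Ad\Gamma(e^{-ik\theta})\,X(e^{ik\theta}f,e^{-ik\theta}g).
\label{nlim}
\end{equation}
If $\chi\equiv0$, each $E(X(f,g))$ is the vacuum expectation of $X(f,g)$. Then (\ref{nlim}) and density give $p\,{\sf n}(h,h)\,p=0$ for all $h$, so that $\cK_0=\CC\Omega$. But $\pi(\sigma^z_1)\Omega$ is a $\sC$-odd unit vector in $\cK_0$. Hence $\chi\equiv1$ and $X(f,g)\in\cA$. It follows that $p$ commutes with all ${\sf n}(h,h')$ and with all pair creation operators $\sum_aa^*(he_a)a^*(h'e_a)$.

\medskip\noindent
$\bullet$ Step 3: $p_n$ is constant. Let $\Psi\in\cK_0$ and $\Psi'\perp\cK_0$ have $n$ particles. From $\langle\Psi',{\sf n}(h,h')\Psi\rangle=0$ we get
\[
\int\langle\Psi'(\theta',\theta_2,\ldots,\theta_n),\Psi(\theta,\theta_2,\ldots,\theta_n)\rangle\,d\theta_2\cdots d\theta_n=0
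\]
for almost all $\theta,\theta'$. The integrand is symmetric in $\theta_2,\ldots,\theta_n$, and $\Psi$ may be multiplied by any bounded product $\prod_j\varphi(\theta_j)$. So the integrand vanishes almost everywhere, and $p_n$ does not depend on $\theta_1$.

Suppose that $p_n$ does not depend on $\theta_1,\ldots,\theta_j$, with $j<n$. Fix the variables after $\theta_{j+1}$, and write $p_n(\theta_{j+1})$. Commutation with $T_j$ reads $p_n(\theta)=\Ad S_j(\theta-\theta')\,p_n(\theta')$. Decompose the factors $j,j+1$ into the three eigenspaces of $S_0$. A non-zero off-diagonal block of $p_n$ would make one of $t_+$, $t_-$, $t_+/t_-$ a character of $\RR$. This is impossible, since these functions are not constant and have limits at infinity.

Thus $p_n$ commutes with the three spectral projections and does not depend on $\theta_{j+1}$. By induction $p_n$ is constant, and it commutes with all permutations and all $\sigma^z_j\sigma^z_{j+1}$.

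\medskip\noindent
$\bullet$ Step 4: conclusion. For even $n\ge2$, the $\sC$-even and $\sC$-odd parts of the neutral subspace of $(\CC^2)^{\otimes n}$ are irreducible under these operators. Indeed, in each part the joint eigenspaces of the $\sigma^z_j\sigma^z_{j+1}$ are lines, and these are permuted transitively. Each corresponding subspace of $\cF^{Q=0}$ is therefore contained in $\cK_0$ or orthogonal to it.

Pair creation connects $n$ to $n+2$, so the alternative depends only on the parity under $\sC$. The vectors $\Omega$ and $\pi(\sigma^z_1)\Omega$ show that both parities lie in $\cK_0$. Hence $\cK_0=\cF^{Q=0}$. The description of $\cA$ follows from Step 1.
\finproof

\begin{coro}
On $\cK_0\ominus\CC\Omega$ the spectrum of $H$ is $[0,\infty)$ and is purely absolutely continuous. For local neutral $A$ and $A'$, the expansion of $\langle A\Omega,U^je^{itH}A'\Omega\rangle$ over states with $0,2,4,\ldots$ spinons converges to this function, absolutely and uniformly in $j$ and $t$.
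\end{coro}

Both statements are immediate from (\ref{disp}) and the Cauchy--Schwarz inequality.

\section{Sectors of non-zero magnetisation}

For $|\beta|<\beta_0$, the transfer matrix is the unitary on $\cK$ defined by $T(\beta)A\Omega=\st_\beta(A)\Omega$. It involves only the XXZ chain and its ground state. Let $\cX$ be the Borel space of finite or infinite multisets $X\subset\RR$ with $\sum_{\theta\in X}1/\cosh\theta<\infty$, and set
\[
\tau_\beta(X)=\prod_{\theta\in X}\frac{\tanh\big(\frac{\theta-\beta}2-\frac{i\pi}4\big)}{\tanh\big(\frac\theta2-\frac{i\pi}4\big)} .
\]

\begin{thm}\label{thmC}
Let $0<\gamma<\pi/2$. There is a unique projection-valued measure ${\sf E}$ on $\cX$, acting in $\cK$, such that $T(\beta)=\int\tau_\beta\,d{\sf E}$ for $|\beta|<\beta_0$. It preserves each $\cK_m$, and
\[
H=\frac{\pi\sin\gamma}\gamma\int_\cX\;\sum_{\theta\in X}\frac1{\cosh\theta}\;d{\sf E}(X).
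\]
On $\cK_m$ it is carried by the finite multisets if $m\gamma\in\pi\ZZ$, and by the infinite multisets otherwise.
\end{thm}

\debproof
$\bullet$ Step 1: construction of ${\sf E}$. The $\st^\kappa_\beta$ commute by (\ref{cov}), so the $T(\beta)$ commute. Let $A$ be local of charge $m$, and let $P_\kappa$ be the distribution of the rapidities in $\pi^\kappa(A)\Omega$. By Lemma \ref{lemT}, the mean number of points per unit interval is uniformly bounded. The $P_\kappa$ are therefore tight on locally finite multisets, and any limit point $P_0$ is carried by $\cX$.

For $\theta\in I$ and bounded $\beta$ one has $\varepsilon_\kappa(\theta-\beta)\le Ce^{-|\theta|}$. Distant points thus contribute uniformly little, in mean, to the phase of $U_\beta U^*$. Along the subsequence, the joint distribution of finitely many $U_\beta U^*$, with arbitrary real $\beta$, converges to that of the $\tau_\beta$ under $P_0$.

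For any word $\st$ in the $\st_\beta^{\pm1}$, we also have $\omega_\kappa(A^*\st^\kappa(A))\to\omega(A^*\st(A))$. So the joint spectral measure in $A\Omega$ of the $T(\beta)$, for rational $|\beta|<\beta_0$, is the image of $P_0$ under $X\mapsto(\tau_\beta(X))_\beta$.

This map is injective, since the zeros of the continuation of $\tau_\beta(X)$ to ${\rm Im}\,\beta=-\pi/2$ give back $X$. It is thus a Borel isomorphism onto its image. The vectors $A\Omega$ are total, so ${\sf E}$ exists and is unique, and $P_0$ is the spectral measure of $A\Omega$. Differentiating at $\beta=0$ on the core of local vectors gives the formula for $H$. We now define $T(\beta)=\int\tau_\beta\,d{\sf E}$ for all real $\beta$.

\medskip\noindent
$\bullet$ Step 2: if $m\gamma\in\pi\ZZ$, Lemma \ref{lemT} shows that the mean number of points under $P_0$ is finite.

\medskip\noindent
$\bullet$ Step 3: for general $m$, put $Y=\pi(\eta^{m\sigma^z_1})$ and $Y_\beta=B(\beta)YB(\beta)^*$. These operators act on $\cF$. Use (\ref{Ab}) and (\ref{Ainf}), and let $\kappa\to0$. For $\beta,a>0$ one obtains
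\[
\langle A\Omega,T(\beta)^*T(\beta+a)A\Omega\rangle=\langle U^{-n}\pi(A^*A)\Omega,\;Y_\beta^*Y_{\beta+a}\Omega\rangle+O(e^{-\beta/r}).
\]
Now $Y_\beta^*Y_{\beta+a}\Omega=B(\beta)Y^*B(a)Y\Omega$, and $B(\beta)$ tends weakly to the projection onto $\Omega$. Therefore $T(\beta)^*T(\beta+a)$ tends weakly on $\cK_m$ to the scalar $\langle Y\Omega,B(a)Y\Omega\rangle$. By spin flip symmetry $\omega(\sigma^z_1)=0$, so that on $\cK_m$
\begin{equation}
\lim_{a\to\infty}\ \mathop{\mbox{w-lim}}_{\beta\to\infty}\ T(\beta)^*T(\beta+a)=|\omega(\eta^{m\sigma^z_1})|^2=\cos^2m\gamma .
\end{equation}
For finite $X$, however, $\overline{\tau_\beta(X)}\,\tau_{\beta+a}(X)\to1$ as $\beta\to\infty$. If $\cos^2m\gamma\ne1$, the spectral projection of the finite multisets must thus vanish on $\cK_m$.
\finproof

\begin{coro}
For every $0<\gamma<\pi/2$, the vectors $\sigma^x_j\Omega$ and $\sigma^y_j\Omega$ are orthogonal to all states with finitely many spinons. Every $n$-spinon contribution to the transverse structure factor is zero.
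\end{coro}

Indeed these vectors lie in $\cK_1\oplus\cK_{-1}$, and $\gamma\notin\pi\ZZ$.

\section{Conclusion}

The space of states proposed for the scaled elliptic algebra at level one is exactly that of the massless XXZ chain in the sector of zero magnetisation. The shift from $r-1$ to $r$ results from removing one Blaschke factor from the wedge algebra. The Fock description fails in the sectors with $m\gamma\notin\pi\ZZ$, where every state contains infinitely many spinons of finite total energy.

Several questions are not settled here. We have not identified $\omega$ with the limit of the ground states of periodic chains; this would follow from the expected uniqueness of the ground state. We have not compared the wave functions $\pi(A)\Omega$ with the explicit form factors of \cite{CKSW}, nor determined the spectral multiplicities in the charged sectors. Finally, the range $\pi/2<\gamma<\pi$ and the algebras ${\cal D}Y_r(sl(N))_1$ with $N>2$ involve bound state poles, for which the proof of Lemma \ref{lemM} does not apply.

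\end{document}
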